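\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\begin{document}

\title[Maximal operators over $\ell^q$ balls]{On weak type $(1,1)$ constants of maximal operators over $\ell^q$ balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the best constant in the weak type $(1,1)$ inequality for the centered Hardy--Littlewood maximal operator over $\ell^q$ balls in $\RR^n$. We prove that it is $O(\log^2 n)$ whenever $q \in [1,2)$ is sufficiently close to $1$ or to $2$. This replaces the bound $O(n \log n)$ of Stein and Str\"omberg. For the other $q \in (1,2)$ the same estimate is reduced to an inequality on the real line.
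\end{abstract}

\maketitle

\section{Introduction}

The behavior of maximal operators over symmetric convex bodies in high dimensions has been studied since the early 1980s. Much is known about the spaces $L^p$ with $p>1$. Bounds independent of the dimension were obtained for all bodies and $p > \frac32$ by Bourgain \cite{B1} and Carbery \cite{C}. For all $p>1$ they were obtained by M\"uller \cite{M} for the $\ell^q$ balls with $1 \leq q<\infty$, and by Bourgain \cite{B2} for cubes.

The endpoint $p=1$ is far less understood. Stein and Str\"omberg \cite{SS} proved that the weak type $(1,1)$ constant is $O(n \log n)$ for every symmetric convex body in $\RR^n$ and $O(n)$ for the Euclidean ball. The problem of finding the true order of growth goes back to their work. For cubes the constants are unbounded \cite{A, Au} and grow at least like $n^{1/4}$ \cite{IS}, so that a power of $n$ cannot be avoided in general.

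Recently, Spector and Stockdale \cite{SpS} lowered the bound for the Euclidean ball to $O(\sqrt n \log n)$. They proved a logarithmic estimate for the heat maximal operator and then passed to balls at the cost of $\sqrt n$. Both this argument and the linear bound of \cite{SS} rest on the heat semigroup. For the $\ell^q$ balls with $q \neq 2$ we know of no published estimate better than $O(n \log n)$.

Our purpose is to show that for two intervals of exponents $q$ no power of $n$ is needed at all. Let $\mathfrak C(n,q)$ be the weak type $(1,1)$ constant for the $\ell^q$ ball in $\RR^n$. Theorems~\ref{thm:line} and~\ref{thm:max} together give the following result.

\begin{theorem}\label{thm:main}
There exists $\epsilon_0>0$ such that for every $q \in [1, 1+\epsilon_0] \cup [2-\epsilon_0, 2)$ we have
$$
\mathfrak C(n,q) \leq C_q \log^2 n, \qquad n \geq 2,
$$
where $C_q$ depends only on $q$.
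\end{theorem}

In particular, the theorem applies to the cross-polytope. We do not obtain the whole range $1 \leq q<2$. For each such $q$ we show that the estimate follows from a one-dimensional inequality, but we verify that inequality only near the two ends.

Let us comment on the method. We dominate the average over a ball, with a loss independent of $n$, by the kernel $\exp(-\sum_j |y_j|^q)$ restricted smoothly to a thin shell. The dilations of this kernel satisfy an evolution equation with jumps in the coordinate directions. For $1<q<2$ the jump kernel changes sign, since the law with density proportional to $e^{-|z|^q}$ is not infinitely divisible \cite{DBPS}. There is thus no Markov semigroup behind the equation, and the main task is to show that it still dissipates a convex functional of linear growth.

Several ingredients have well-known sources. Energy estimates for truncations of solutions with $L^1$ data go back to Boccardo and Gallou\"et \cite{BG}, and our way of estimating increments in time is familiar from Alt and Luckhaus \cite{AL}. The last step is to control half a derivative in logarithmic time and to sum over $\log n$ scales. It parallels the corresponding step in \cite{SpS}, where the half derivative comes from partial balayage.

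\section{Preliminaries}

Throughout, $1 \leq q < 2$, and we put
$$
\epsilon = 2-q, \qquad \ell = \log(e/\epsilon), \qquad \la x \ra = (1+|x|^2)^{1/2}.
$$
The letters $C$ and $c$ denote positive absolute constants, and any dependence on parameters is shown by subscripts. We write $X \approx Y$ if $cY \leq X \leq CY$. The Fourier transform is $\hat g(\xi) = \int g(z) e^{-i z \cdot \xi} \, dz$.

For $y \in \RR^n$ let $R(y) = \sum_{j=1}^n |y_j|^q$, and let $B = \{ y : R(y) \leq 1\}$. Given $I \subset (0,\infty)$, we define
$$
\MM_I f(x) = \sup_{r \in I} \frac{1}{|rB|} \int_{rB} |f(x-y)| \, dy.
$$
The \emph{weak type $(1,1)$ constant} of $\MM_I$ is the least number $\|\MM_I\|$ such that
$$
\lambda \, |\{ \MM_I f > \lambda\}| \leq \|\MM_I\| \, \|f\|_1, \qquad f \in L^1(\RR^n), \ \lambda>0.
$$
Thus $\mathfrak C(n,q) = \|\MM_{(0,\infty)}\|$. Since $|(1+\frac1n) B| \leq e|B|$, the localization theorem of Naor and Tao takes the following form here.

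\begin{fact}\label{fact:NT}
{\rm (\cite[Theorem 1.1]{NT})} We have $\mathfrak C(n,q) \leq C \big( 1 + \sup_{r>0} \|\MM_{[r,nr]}\| \big)$.
\end{fact}

Let us now describe the generator of dilations of $e^{-|z|^q}$. We set
$$
p(\xi) = \int_\RR e^{-|z|^q} e^{-iz\xi} \, dz, \qquad a(\xi) = - \frac{\xi p'(\xi)}{p(\xi)}.
$$
By Bernstein's theorem, $e^{-|z|^q} = \int_0^\infty e^{-vz^2} d\nu(v)$ for a probability measure $\nu$ on $(0,\infty)$. Hence $p(\xi)$ and $-p'(\xi)/\xi$ are positive and decreasing for $\xi>0$. The next lemma comes from a uniform version of the classical asymptotic formula for $p$ (cf.\ \cite{P}).

\begin{lemma}\label{lem:a}
For $\xi \in \RR$ and $j \geq 0$ the following assertions hold:
\begin{enumerate}[label=\rm(\alph*)]
\item $a(\xi) \geq c \ell^{-5} \min\{\xi^2, 1\}$,
\item $|\partial_\xi^j (1+q-a(\xi))| \leq C_j \ell^{C_j} \la \xi \ra^{-3/4}$,
\item $|\partial_\xi^j (a(\xi) - \xi^2/2)| \leq C_j \epsilon^{1/2}$, provided that $\epsilon \leq c$ and $\xi^2 \leq \ell - 1$.
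\end{enumerate}
Moreover, for some $\theta_q>0$ the function $p$ extends holomorphically and without zeros to $\{ |\operatorname{Im} \xi| < \theta_q \la \operatorname{Re} \xi \ra \}$, and $|1+q-a(\xi)| \leq C_q \la \xi \ra^{-3/4}$ there.
\end{lemma}

\begin{proof}
Let $p_2(\xi) = \sqrt\pi e^{-\xi^2/4}$ and $L_\pm = e^{\pm i \pi/6} (0,\infty)$. Rotating the contour, we get
$$
p(\xi) - p_2(\xi) = \sum_\pm \int_{L_\pm} \big( e^{-z^q} - e^{-z^2} \big) e^{\pm i \xi z} \, dz, \qquad \xi>0.
$$
This extends $p$ to the sector $|\arg \xi| < \pi/12$, in which $|e^{\pm i \xi z}| \leq e^{-|\xi||z|/4}$ for $z \in L_\pm$. For $s \in [q,2]$ and $z \in L_\pm$ we have
$$
\big| \partial_s ( e^{-z^s} - 1 + z^s ) \big| \leq |z|^{2s} |\log z| \leq C \big( |z|^{q+3/4} + |z|^5 \big),
$$
and also $\sum_\pm \int_{L_\pm} z^s e^{\pm i\xi z} dz = -2\Gamma(1+s) \sin(\pi s/2) \, \xi^{-1-s}$. Therefore, in the sector,
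$$
p(\xi) = p_2(\xi) + b_q \xi^{-1-q} + O\big( \epsilon |\xi|^{-q-7/4} \big), \qquad |\xi| \geq 1,
$$
where $b_q = 2\Gamma(1+q) \sin(\pi q/2) \approx \epsilon$. If $|\xi| \geq C\ell$, then $p_2$ is absorbed by the error term, so that $p(\xi) = b_q \xi^{-1-q} (1 + O(|\xi|^{-3/4}))$. By Cauchy's estimates, $|1+q-a(\xi)| \leq C|\xi|^{-3/4}$ for $|\xi| \geq C\ell$ in a smaller sector. The function $p$ is even, positive on $\RR$, and holomorphic for $|\operatorname{Im} \xi|<1$, so the last assertion of the lemma follows. We also obtain (a) and (b) for $|\xi| \geq \xi_0 = C_0 \ell$, with $C_0$ a large absolute constant, together with
\begin{equation}\label{eq:xi0}
p(\xi_0) \geq c \epsilon \ell^{-3}, \qquad -p'(\xi_0)/\xi_0 \geq c \epsilon \ell^{-5}.
\end{equation}

Now let $0 < \xi \leq \xi_0$. Directly from the definition of $p$,
\begin{equation}\label{eq:close}
|p^{(j)}(\xi) - p_2^{(j)}(\xi)| \leq C_j \epsilon, \qquad |p'(\xi) - p_2'(\xi)| \leq C \epsilon \xi.
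\end{equation}
Put $w = p_2(\xi) + \epsilon$. Then $|p^{(j)}(\xi)| \leq C_j \ell^j w$. Furthermore,
$$
p(\xi) \geq c \ell^{-3} w, \qquad -p'(\xi)/\xi \geq c \ell^{-5} w.
$$
Indeed, if $p_2(\xi) \geq C\epsilon$, then this follows from \eqref{eq:close}, and otherwise it follows from \eqref{eq:xi0} by monotonicity. These estimates give (a) and (b) for $|\xi| \leq \xi_0$.

Finally, if $\xi^2 \leq \ell-1$, then $p_2(\xi) \geq \epsilon^{1/4}$. By \eqref{eq:close}, the function $\zeta = p/p_2 - 1$ satisfies $|\zeta^{(j)}(\xi)| \leq C_j \epsilon^{3/4} \ell^{j}$. Since $a - \xi^2/2 = -\xi \zeta'/(1+\zeta)$, we get (c).
\end{proof}

Let $\Pi$ be the real even function with $\hat \Pi = 1+q-a$. By Lemma~\ref{lem:a}(b) and the equality $a(0)=0$,
\begin{equation}\label{eq:Pi}
\| \la \cdot \ra^j \Pi \|_2 \leq C_j \ell^{C_j}, \qquad a(\xi) = \int_\RR (1 - \cos u\xi) \, \Pi(u) \, du.
\end{equation}

Next we introduce the functional to be dissipated. Let $\Phi(0) = \Phi'(0) = 0$ and, for $s>0$,
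$$
\Phi''(s) = \frac{1}{s(4+\log^2 s)}, \qquad W(s) = s^2 \Phi''(s), \qquad \Theta(s) = \int_0^s \sqrt{\Phi''}.
$$
Then $0 \leq \Phi' \leq 2$, $\Theta(s)^2 \leq Cs$, and
\begin{equation}\label{eq:W}
\kappa^{1/2} W(s) \leq W(\kappa s) \leq \kappa^{3/2} W(s), \qquad \kappa \geq 1.
\end{equation}
We denote
$$
\Sigma(s,s') = (s-s') \big( \Phi'(s) - \Phi'(s') \big), \qquad \Delta(s,s') = \big( \Theta(s) - \Theta(s') \big)^2.
$$
If $s \geq s'>0$ and $d = \log(s/s')$, then
\begin{gather}
\Delta \approx W(s) \min\{d^2, 1\}, \qquad \Delta \leq \Sigma \leq C \la d \ra^3 \Delta, \label{eq:SD} \\
\Sigma - \Delta \leq C d^2 \Delta \qquad \text{for } d \leq 1. \label{eq:quartic}
\end{gather}
Indeed, the first estimate follows from \eqref{eq:W}. The upper bound for $\Sigma$ follows from $s - s' \leq s\min\{d,1\}$ and $\Phi'(s) - \Phi'(s') \leq C d \la d \ra^2 / (4+\log^2 s)$. For the remaining two estimates we use the identity
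$$
\Sigma - \Delta = \frac12 \int_{s'}^s \int_{s'}^s \big( \sqrt{\Phi''(x)} - \sqrt{\Phi''(y)} \big)^2 \, dx \, dy.
$$
The bound $\Delta \leq \Sigma$ is the one behind the Stroock--Varopoulos inequality \cite{V}. Since $\Pi$ is signed, we shall also need to know that the difference vanishes to fourth order.

Lastly, fix a nonzero real Schwartz function $\chi_0$ with $\operatorname{supp} \hat\chi_0 \subset [-\frac12,\frac12]$, and let $\eta = \chi_0^2 * \la \cdot \ra^{-2}$. Then
\begin{equation}\label{eq:eta}
\eta(s) \approx \la s \ra^{-2}, \qquad |\eta^{(j)}| \leq C_j \eta, \qquad \operatorname{supp} \hat\eta \subset [-1,1].
\end{equation}

In Section 3 we formulate the one-dimensional inequality and prove it for $q$ near $1$ and near $2$. In Section 4 we show that, for any $q \in [1,2)$, it implies the maximal estimate.

\section{On a one-dimensional inequality}

For $A \geq 1$ and $\sigma \in \RR$ put $h_\sigma(v) = v - \log \eta(v/A - \sigma)$. By \eqref{eq:eta} there is an absolute constant $A_0 \geq 1$ such that
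$$
\tfrac12 \leq h_\sigma' \leq 2, \qquad |h_\sigma^{(j)}| \leq C_j, \quad j \geq 1,
$$
whenever $A \geq A_0$. Let $\CCC$ be the class of all functions of the form
\begin{equation}\label{eq:class}
\phi(x) = \int_{\RR^2} e^{-h_\sigma(|x-y|^q)} \, d\pi(y,\sigma), \qquad x \in \RR,
\end{equation}
where $A \geq A_0$ and $\pi$ is a nonzero finite positive measure. Each $\phi \in \CCC$ is positive, continuous, and integrable. We define
$$
S_\phi(u) = \int_\RR \Sigma\big(\phi(x), \phi(x+u)\big) \, dx, \qquad D_\phi(u) = \int_\RR \Delta\big(\phi(x), \phi(x+u)\big) \, dx,
$$
and $\EEE(\phi) = \int_0^1 D_\phi(u) \, du$. By Plancherel's theorem,
$$
D_\phi(u) = \frac1\pi \int (1-\cos u\xi) |\widehat{\Theta \circ \phi}|^2 d\xi, \qquad \EEE(\phi) \approx \int \min\{\xi^2,1\} |\widehat{\Theta \circ \phi}|^2 d\xi.
$$
Consequently, using Lemma~\ref{lem:a}(a) and \eqref{eq:Pi}, we get
\begin{equation}\label{eq:D}
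D_\phi(u) \leq C \la u \ra^2 \EEE(\phi), \qquad \int_\RR \Pi(u) D_\phi(u) \, du \geq c \ell^{-5} \EEE(\phi).
\end{equation}
What we need is the second of these estimates with $S_\phi$ in place of $D_\phi$:
\begin{enumerate}[label=(C)]
\item there exists $c_q>0$ such that
$$
\int_\RR \Pi(u) S_\phi(u) \, du \geq c_q \, \EEE(\phi), \qquad \phi \in \CCC.
$$
\end{enumerate}

\begin{theorem}\label{thm:line}
There exists $\epsilon_0>0$ such that {\rm (C)} holds for $q \in [1,1+\epsilon_0] \cup [2-\epsilon_0,2)$.
\end{theorem}

We begin with three lemmas. Fix $\phi \in \CCC$ and put
$$
\Lambda = \log \phi, \qquad m(x) = 1 + \max_{|v| \leq 1} \big( \Lambda(x+v) - \Lambda(x) \big).
$$
Let $\EE_x$ denote expectation with respect to the probability measure $\phi(x)^{-1} e^{-h_\sigma(|x-y|^q)} d\pi(y,\sigma)$. Under this expectation we write $z = x-y$.

\begin{lemma}\label{lem:harnack}
For all $x, u \in \RR$ and $j \geq 1$ we have
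\begin{enumerate}[label=\rm(\alph*)]
\item $\EE_x \la z \ra^{j(q-1)} \leq C_j m(x)^j$,
\item $\Lambda(x) - \Lambda(x+u) \leq C m(x) |u| \la u \ra$,
\item $\Lambda \geq \Lambda(x) - 3$ on at least one of the intervals $[x-1,x]$, $[x,x+1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start from the identity
\begin{equation}\label{eq:ratio}
\frac{\phi(x+u)}{\phi(x)} = \EE_x \exp\big( h_\sigma(|z|^q) - h_\sigma(|z+u|^q) \big).
\end{equation}
Let $X = |z|^{q-1}$. If $|z| \geq 2$, then $|z|^q - (|z|-1)^q \geq X/2$. Thus, \eqref{eq:ratio} with $u = \pm 1$ gives $\EE_x e^{X/4} \leq C e^{m(x)}$. Since $X^j \leq (8m(x))^j + C_j e^{X/4 - m(x)}$, we obtain (a).

Part (b) follows from \eqref{eq:ratio}, Jensen's inequality, part (a), and the bound $\big| |z+u|^q - |z|^q \big| \leq C|u| (X + \la u \ra)$.

For (c), suppose that the event $z \leq 0$ has probability at least $\frac12$, the other case being symmetric. On this event $|z+u|^q \leq |z|^q + 1$ for $u \in [0,1]$. Hence \eqref{eq:ratio} gives $\phi(x+u) \geq \frac12 e^{-2} \phi(x)$.
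\end{proof}

For $k \in \ZZ$ denote
$$
I_k = [k-1,k+1], \qquad L_k = \max_{[k-2,k+2]} \Lambda, \qquad W_k = W(e^{L_k}).
$$
On $I_k$ we have $m \leq 1 + L_k - \Lambda$, so \eqref{eq:W} yields
\begin{equation}\label{eq:Wk}
W(\phi(x)) \, m(x)^j \leq C_j W_k, \qquad x \in I_k, \ j \geq 0.
\end{equation}
We call $k$ \emph{steep} if $\Lambda < L_k - 4$ everywhere on $I_k$, and \emph{regular} otherwise. If $k$ is regular, then $\Lambda(x) \geq L_k - 4$ and $m(x) \leq 5$ at some point $x \in I_k$. By Lemma~\ref{lem:harnack}(b), it follows that
\begin{equation}\label{eq:regular}
\Lambda \geq L_k - C, \quad m \leq C, \quad \text{and $\Lambda$ is $C$-Lipschitz on } I_k.
\end{equation}

\begin{lemma}\label{lem:S}
We have
$$
\sum_{k \text{ \rm steep}} W_k \leq C \EEE(\phi) \qquad \text{and} \qquad S_\phi(u) \leq C \la u \ra^8 \EEE(\phi), \quad u \in \RR.
$$
\end{lemma}

\begin{proof}
Let $k$ be steep. By Lemma~\ref{lem:harnack}(c), we have $\Lambda \geq L_k - 3$ on a unit interval contained in $[k-3,k+3]$. For $y$ in this interval and $x \in I_k$, \eqref{eq:SD} gives $\Delta(\phi(x),\phi(y)) \geq cW_k$. Integrating in $x$ and $y$ and summing over $k$, we see that the sum in question is at most $C \int_{-4}^4 D_\phi \leq C\EEE(\phi)$.

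For the second estimate it suffices, by symmetry, to integrate over those $x$ for which $\phi(x) \geq \phi(x+u)$. For such $x$, Lemma~\ref{lem:harnack}(b) and \eqref{eq:SD} give
$$
\Sigma\big(\phi(x),\phi(x+u)\big) \leq C \la u \ra^6 m(x)^3 \Delta\big(\phi(x),\phi(x+u)\big).
$$
By \eqref{eq:regular}, the intervals $I_k$ with regular $k$ contribute at most $C \la u \ra^6 D_\phi(u)$. If $k$ is steep, then the right hand side is at most $C \la u \ra^6 W_k$ on $I_k$, by \eqref{eq:SD} and \eqref{eq:Wk}. It remains to use the first part and \eqref{eq:D}.
\end{proof}

The third lemma is needed only for $q$ near $2$. In that case $\Pi$ acts on smooth functions almost like a second order differential operator, and so it nearly annihilates the remainder $\Sigma - \Delta$.

Choose a smooth function $\vartheta \colon \RR \to [0,1]$ which vanishes on $(-\infty,-1]$ and satisfies $\vartheta(d) + \vartheta(-d) = 1$. Let
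$$
\varrho(\alpha,\beta) = \vartheta(\alpha-\beta) \, (\Sigma - \Delta)(e^\alpha, e^\beta).
$$
The derivatives of $\alpha \mapsto \Phi'(e^\alpha)$ and $\alpha \mapsto \Theta(e^\alpha)$ of order $j \geq 1$ are bounded by $C_j/(4+\alpha^2)$ and $C_j W(e^\alpha)^{1/2}$, respectively. Hence, as in \eqref{eq:SD},
\begin{equation}\label{eq:rho}
|\partial_\alpha^j \varrho(\alpha,\beta)| \leq C_j W(e^\alpha) \la \alpha - \beta \ra^3, \qquad j \geq 0.
\end{equation}
By \eqref{eq:quartic}, the derivatives with $j \leq 3$ vanish for $\alpha = \beta$. Choose also a smooth function $\chi \geq 0$, supported in $[-1,1]$, with $\sum_{k \in \ZZ} \chi(\cdot - k) = 1$, and define
$$
Y(k,y) = \int_\RR \Pi(x-y) \, \chi(x-k) \, \varrho\big( \Lambda(x), \Lambda(y) \big) \, dx.
$$

\begin{lemma}\label{lem:Y}
If $\epsilon \leq c$, then for every $b>0$ we have
$$
|Y(k,y)| \leq C_b \, \ell^{-b} \la y-k \ra^{-4} W_k, \qquad k \in \ZZ, \ y \in \RR.
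$$
\end{lemma}

\begin{proof}
Let $J \geq 2$ be an integer to be chosen in terms of $b$, and put $\tau = \epsilon^{1/(2J)}$. We first remove the cusp of $|z|^q$. The function $\psi(z) = (z^2+\tau^2)^{q/2}$ satisfies
$$
0 \leq \psi(z) - |z|^q \leq \tau, \qquad |\psi'(z)| \leq 2 \la z \ra^{q-1}, \qquad |\psi^{(j)}(z)| \leq C_J, \quad 2 \leq j \leq 2J.
$$
To check the last bound, write $\psi = w^2 w^{-\epsilon}$ with $w = (z^2+\tau^2)^{1/2}$. Since $|(w^{-\epsilon})^{(i)}| \leq C_i \epsilon w^{-\epsilon-i}$ for $i \geq 1$, we get $|\psi''| \leq C\tau^{-\epsilon} \leq C$ and $|\psi^{(j)}| \leq C_j \epsilon \tau^{-2J} = C_j$ for $3 \leq j \leq 2J$.

Define $\phi_0$ by \eqref{eq:class} with $\psi(x-y)$ in place of $|x-y|^q$, and let $\Lambda_0 = \log \phi_0$. Then $|\Lambda_0 - \Lambda| \leq 2\tau$. Differentiating under the integral sign and using Lemma~\ref{lem:harnack}(a), we get $|\phi_0^{(j)}| \leq C_J m^j \phi$. Hence
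$$
|\Lambda_0^{(j)}| \leq C_J m^j, \qquad 1 \leq j \leq 2J.
$$

Fix $k$ and $y$, and put $g(x) = \chi(x-k) \varrho(\Lambda_0(x), \Lambda(y))$. Let $x \in I_k$ and $|\alpha - \Lambda(x)| \leq 2\tau$. If $(\alpha, \Lambda(y))$ lies in the support of $\varrho$, then Lemma~\ref{lem:harnack}(b) gives
$$
-1 \leq \alpha - \Lambda(y) \leq C m(x) \la y-k \ra^2.
$$
Therefore, by \eqref{eq:rho} and \eqref{eq:Wk},
\begin{gather*}
|g^{(j)}(x)| \leq C_J \la y-k \ra^6 W_k, \qquad 0 \leq j \leq 2J, \\
\big| g(x) - \chi(x-k) \varrho(\Lambda(x),\Lambda(y)) \big| \leq C \tau \la y-k \ra^6 W_k.
\end{gather*}
For any function $P$ we have
\begin{equation}\label{eq:CS}
\int_{I_k} |P(y-x)| \, dx \leq C \la y-k \ra^{-10} \| \la \cdot \ra^{10} P \|_2.
\end{equation}
In view of \eqref{eq:Pi}, it follows that $|Y(k,y) - \Pi * g(y)| \leq C \tau \ell^C \la y-k \ra^{-4} W_k$.

Now write
$$
\Pi * g = (1+q) g + \tfrac12 g'' + P * (1-\partial^2)^J g, \qquad \hat P(\xi) = \frac{\xi^2/2 - a(\xi)}{(1+\xi^2)^J}.
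$$
The first two terms vanish at $y$ unless $y \in I_k$. In that case they are bounded at $y$ by $C_J \tau W_k$, because $|\Lambda_0(y) - \Lambda(y)| \leq 2\tau$ and $\partial_\alpha^j \varrho$ vanishes on the diagonal for $j \leq 2$. To estimate $P$ we use Lemma~\ref{lem:a}(c) for $\xi^2 \leq \ell-1$ and Lemma~\ref{lem:a}(b) elsewhere. This gives
$$
\| \la \cdot \ra^{10} P \|_2 \leq C \| \hat P \|_{H^{10}} \leq C_J \big( \epsilon^{1/2} + \ell^{C-J} \big),
$$
where the constant $C$ in the exponent does not depend on $J$. Applying \eqref{eq:CS} once more, we conclude that
$$
|Y(k,y)| \leq C_J \big( \tau \ell^C + \epsilon^{1/2} + \ell^{C-J} \big) \la y-k \ra^{-4} W_k.
$$
It remains to take $J \geq C + b$ and to note that any positive power of $\epsilon = e^{1-\ell}$ decays faster than every negative power of $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Consider first $q$ near $1$. For $q=1$ we have $p(\xi) = 2/(1+\xi^2)$ and $\Pi(u) = e^{-|u|}$. As $q \to 1$, all derivatives of $\hat\Pi$ converge pointwise to those of $2/(1+\xi^2)$. By Lemma~\ref{lem:a}(b) and dominated convergence, they converge in $L^2$ as well. Hence $\int |\Pi(u) - e^{-|u|}| \la u \ra^8 du \to 0$. Since $S_\phi \geq D_\phi$, Lemma~\ref{lem:S} gives
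$$
\int_\RR \Pi S_\phi \geq \Big( e^{-1} - C \int_\RR \big| \Pi(u) - e^{-|u|} \big| \la u \ra^8 \, du \Big) \EEE(\phi),
$$
and (C) follows if $q-1$ is small enough.

Now let $q$ be near $2$. As $\Pi$ is even and $\Sigma - \Delta$ is symmetric,
\begin{equation}\label{eq:split}
\int_\RR \Pi S_\phi = \int_\RR \Pi D_\phi + 2 \sum_{k \in \ZZ} \int_\RR Y(k,y) \, dy,
\end{equation}
with absolute convergence by Lemma~\ref{lem:S}. Let $\delta \in (0,1]$. We call a pair $(k,y)$ \emph{flat} if $|\Lambda(x) - \Lambda(y)| \leq \delta$ for all $x \in I_k$. We split the last term of \eqref{eq:split} into three parts.

By \eqref{eq:quartic}, \eqref{eq:D}, and \eqref{eq:Pi}, the flat pairs contribute at most
$$
C \delta^2 \int_\RR |\Pi| D_\phi \leq C \delta^2 \ell^{C_*} \EEE(\phi)
$$
in absolute value, where $C_*$ is an absolute constant.

By Lemmas~\ref{lem:Y} and~\ref{lem:S}, the pairs with steep $k$ contribute at most $C_b \ell^{-b} \EEE(\phi)$.

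Finally, suppose that $k$ is regular and $(k,y)$ is not flat. By \eqref{eq:regular}, we have $|\Lambda(x) - \Lambda(y)| \geq \delta/2$ for all $x$ in a subinterval of $I_k$ of length $c\delta$. Using \eqref{eq:regular} again, together with \eqref{eq:SD}, we get
$$
W_k \leq C \delta^{-3} \int_{I_k} \Delta\big( \phi(x), \phi(y) \big) \, dx.
$$
By Lemma~\ref{lem:Y} and \eqref{eq:D}, such pairs contribute at most
$$
C_b \ell^{-b} \delta^{-3} \int_\RR \la u \ra^{-4} D_\phi(u) \, du \leq C_b \ell^{-b} \delta^{-3} \EEE(\phi).
$$

We take $\delta = \ell^{-3-C_*/2}$ and $b = 15 + 3C_*/2$. Then \eqref{eq:split} and \eqref{eq:D} give
$$
\int_\RR \Pi S_\phi \geq \big( c \ell^{-5} - C \ell^{-6} \big) \EEE(\phi).
$$
Thus (C) holds if $\ell$ is large enough, that is, if $2-q$ is small enough.
\end{proof}

\section{Maximal operators on $\RR^n$}

In this section $q \in [1,2)$ is arbitrary and $n \geq 2$. Our goal is the following criterion.

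\begin{theorem}\label{thm:max}
If $q$ satisfies {\rm (C)}, then $\mathfrak C(n,q) \leq C_q \log^2 n$ for all $n \geq 2$.
\end{theorem}

Let $A \geq A_0$ be a large parameter, which will be chosen depending only on $q$. Put $N = n/q$ and define
$$
K_\rho(y) = \frac{e^{N}}{N^N |B|} \, e^{-R(y)} \, \eta\Big( \frac{R(y)}{A} - \rho \Big), \qquad \rho \in \RR, \ y \in \RR^n.
$$
With $\rho_0 = N/A$ and $B_0 = N^{1/q} B$ we have
\begin{equation}\label{eq:K}
K_{\rho_0} \geq c \, \frac{\mathbf 1_{B_0}}{|B_0|}, \qquad \int_{\RR^n} K_\rho \leq CA, \qquad K_{\rho+r} \leq C \la r \ra^2 K_\rho.
\end{equation}
The first and third estimates follow from \eqref{eq:eta}, since $|B_0| = N^N |B|$ and $e^{v} \la v \ra^{-2} \geq c$ for $v \geq 0$. For the second one, note that $R$ maps Lebesgue measure to $|B| N v^{N-1} dv$ and that $e^{-v} v^{N-1} \leq e^{1-N} N^{N-1}$.

Fix a nonzero $f \in L^1(\RR^n)$ with $f \geq 0$, and let
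$$
F_\rho(x,t) = \int_{\RR^n} K_\rho(y) f(x - e^t y) \, dy, \qquad t \in \RR.
$$
This function is positive and continuous, and $t \mapsto F_\rho(\cdot,t)$ is of class $C^1$ with values in $L^1(\RR^n)$. When the time $t$ is fixed, we write
$$
\nabla_{j,u} g(x) = g(x + e^t u e_j) - g(x),
$$
where $e_1, \dots, e_n$ is the standard basis of $\RR^n$. The first lemma says that the restriction to a shell changes the evolution only by a term of relative size $1/A$.

\begin{lemma}\label{lem:evolution}
If $A$ is large enough in terms of $q$, then there is a function $H(u,r)$, even in $u$ and depending only on $q$ and $A$, such that
\begin{equation}\label{eq:evolution}
\partial_t F_\rho = \sum_{j=1}^n \int_\RR \Pi(u) \nabla_{j,u} F_\rho \, du + \sum_{j=1}^n \int_{\RR^2} H(u,r) \nabla_{j,u} F_{\rho+r} \, du \, dr.
\end{equation}
Moreover, $\omega(r) = \la r \ra^3 \int |H(u,r)| \la u \ra^8 \, du$ satisfies $\int_\RR \omega \leq C_q/A$.
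\end{lemma}

\begin{proof}
For complex $\gamma$ near $1$ let $p_\gamma$ be the Fourier transform of $e^{-\gamma|z|^q}$. By Lemma~\ref{lem:a} and analytic continuation, $p_\gamma(\xi) = \gamma^{-1/q} p(\gamma^{-1/q} \xi)$. Thus $-\xi p_\gamma'(\xi)/p_\gamma(\xi) = a(\gamma^{-1/q}\xi)$. Define the even function $\Pi_\gamma$ by
$$
\hat\Pi_\gamma(\xi) = 1 + q - a(\gamma^{-1/q} \xi).
$$
By the last part of Lemma~\ref{lem:a} and Cauchy's estimates, $\gamma \mapsto \hat\Pi_\gamma$ is a bounded holomorphic map from a disc about $1$ into the Sobolev space $H^9(\RR)$. Hence $\gamma \mapsto \Pi_\gamma$ is a bounded holomorphic map into $L^1(\la u \ra^8 du)$. Also, $\Pi_1 = \Pi$ and
\begin{equation}\label{eq:gen}
\xi p_\gamma'(\xi) = p_\gamma(\xi) \int_\RR (e^{iu\xi} - 1) \, \Pi_\gamma(u) \, du.
\end{equation}

Put $\gamma(\tau) = 1 - i\tau/A$. Fourier inversion for $\eta$ gives
\begin{equation}\label{eq:Fhat}
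\hat F_\rho(\xi,t) = \frac{e^N \hat f(\xi)}{2\pi N^N |B|} \int_{-1}^1 \hat\eta(\tau) \, e^{-i\tau\rho} \prod_{j=1}^n p_{\gamma(\tau)}(e^t \xi_j) \, d\tau.
\end{equation}
Let $\chi_1$ be a smooth even function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. We set
$$
H(u,r) = \frac{1}{2\pi} \int_\RR \chi_1(\tau) \big( \Pi_{\gamma(\tau)}(u) - \Pi(u) \big) e^{i\tau r} \, d\tau.
$$
For $|\tau| \leq 2$, the difference $\Pi_{\gamma(\tau)} - \Pi$ and its first five derivatives in $\tau$ have norm at most $C_q/A$ in $L^1(\la u \ra^8 du)$. Integrating by parts five times, we get the estimate for $\omega$. Furthermore,
$$
\Pi_{\gamma(\tau)}(u) = \Pi(u) + \int_\RR H(u,r) e^{-i\tau r} \, dr, \qquad |\tau| \leq 1.
$$
Differentiating \eqref{eq:Fhat} in $t$ and inserting \eqref{eq:gen} and this identity, we obtain the Fourier transform of \eqref{eq:evolution}. Both sides of \eqref{eq:evolution} belong to $L^1(\RR^n)$ by \eqref{eq:K}, so they are equal.
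\end{proof}

Since $\Pi$ and $H$ are even in $u$, for every $g \in L^\infty(\RR^n)$ we have
\begin{equation}\label{eq:weak}
\begin{split}
\int_{\RR^n} g \, \partial_t F_\rho \, dx = & -\frac12 \sum_{j=1}^n \int_\RR \Pi(u) \int_{\RR^n} \nabla_{j,u} F_\rho \, \nabla_{j,u} g \, dx \, du \\
& - \frac12 \sum_{j=1}^n \int_{\RR^2} H(u,r) \int_{\RR^n} \nabla_{j,u} F_{\rho+r} \, \nabla_{j,u} g \, dx \, du \, dr.
\end{split}
\end{equation}

Let us denote
\begin{align*}
E_\rho(t) &= \sum_{j=1}^n \int_0^1 \int_{\RR^n} \big( \nabla_{j,u} \Theta(F_\rho) \big)^2 \, dx \, du, \\
S_\rho(t,u) &= \sum_{j=1}^n \int_{\RR^n} \nabla_{j,u} F_\rho \, \nabla_{j,u} \Phi'(F_\rho) \, dx.
\end{align*}
Observe that for each $x$, $t$, and $j$ the function $v \mapsto F_\rho(x + e^t v e_j, t)$ belongs to $\CCC$. Indeed, the other $n-1$ coordinates only multiply the kernel by a factor and shift the argument of $\eta$, and both effects are absorbed in the measure $\pi$ of \eqref{eq:class}. Integrating Lemma~\ref{lem:S} and condition (C) over all lines parallel to the axes, we get
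\begin{equation}\label{eq:lines}
S_\rho(t,u) \leq C \la u \ra^8 E_\rho(t), \qquad \int_\RR \Pi(u) S_\rho(t,u) \, du \geq c_q E_\rho(t).
\end{equation}

We also need to compare different values of $\rho$. Given $\rho$, $t$, $j$, $u$, and $x$, let $s$ and $s'$ be the values of $F_\rho(\cdot,t)$ at $x + e^t u e_j$ and at $x$, and let $\varkappa = \int_0^1 \Phi''(s' + v(s-s')) \, dv$. Then $\nabla_{j,u} \Phi'(F_\rho) = \varkappa \nabla_{j,u} F_\rho$. By \eqref{eq:K} and \eqref{eq:W}, replacing $\rho$ with $\rho+r$ changes $\varkappa$ by a factor of at most $C \la r \ra^3$. Hence \eqref{eq:lines} implies
\begin{equation}\label{eq:compare}
\sum_{j=1}^n \int_{\RR^n} \varkappa \, (\nabla_{j,u} F_{\rho+r})^2 \, dx \leq C \la r \ra^3 \la u \ra^8 E_{\rho+r}(t), \qquad r \in \RR.
\end{equation}

\begin{lemma}\label{lem:energy}
Assume {\rm (C)}. One can choose $A$, depending only on $q$, so that
$$
\sup_{\rho \in \RR} \int_\RR E_\rho(t) \, dt \leq C_q \|f\|_1.
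$$
\end{lemma}

\begin{proof}
Put $\Psi_\rho(t) = \int \Phi(F_\rho(x,t)) \, dx$. By \eqref{eq:K} we have
$$
0 \leq \Psi_\rho(t) \leq CA \|f\|_1, \qquad E_\rho(t) \leq CnA \|f\|_1.
$$
We apply \eqref{eq:weak} with $g = \Phi'(F_\rho(\cdot,t))$. The first term is estimated by \eqref{eq:lines}. In the second one we use the inequality
$$
2 |\nabla_{j,u} F_{\rho+r} \, \nabla_{j,u} g| \leq \varkappa (\nabla_{j,u} F_{\rho+r})^2 + \varkappa (\nabla_{j,u} F_\rho)^2
$$
and \eqref{eq:compare}. This gives
$$
\Psi_\rho'(t) \leq -\frac{c_q}{2} E_\rho(t) + C \int_\RR \omega(r) \big( E_\rho(t) + E_{\rho+r}(t) \big) \, dr.
$$
For $T>0$ the quantity $E^*_T = \sup_\rho \int_{-T}^T E_\rho(t) \, dt$ is finite. Integrating over $[-T,T]$ and taking the supremum in $\rho$, we obtain
$$
\frac{c_q}{2} E^*_T \leq CA\|f\|_1 + \frac{C_q}{A} E^*_T.
$$
The constants $c_q$ and $C_q$ do not depend on $A$. We choose $A \geq 4C_q/c_q$, absorb the last term, and let $T \to \infty$.
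\end{proof}

From now on $A$ is fixed. We write $F = F_{\rho_0}$ and $E = E_{\rho_0}$, and consider the truncation
$$
G = \frac{F}{1+F}.
$$

\begin{lemma}\label{lem:time}
Assume {\rm (C)}. Then for $0 < h \leq 1$ we have
$$
\int_\RR \int_{\RR^n} \big( G(x,t+h) - G(x,t) \big)^2 \, dx \, dt \leq C_q h \|f\|_1.
$$
\end{lemma}

\begin{proof}
Fix $t$ and $t'$ with $|t-t'| \leq 1$. Let $G' = G(\cdot,t')$ and
$$
g = \frac{G'}{(1+F(\cdot,t))^2} = \big( 1 - G(\cdot,t) \big)^2 G',
$$
so that $g \, \partial_t F = G' \partial_t G$ at time $t$. We use the notation $s$, $s'$, $\varkappa$ introduced above, with $\rho = \rho_0$, and abbreviate $\nabla_{j,u}$ to $\nabla$. Since $(1+v)^{-2} \leq C\Phi''(v)$, we have
$$
\frac{1}{(1+s)(1+s')} = \int_0^1 \frac{dv}{(1+s'+v(s-s'))^2} \leq C \min\{ \varkappa, \sqrt\varkappa \}.
$$
In particular, at time $t$,
\begin{equation}\label{eq:G}
|\nabla G| \leq C \varkappa |\nabla F|, \qquad (\nabla G)^2 \leq C \varkappa (\nabla F)^2.
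\end{equation}
Recall that $0 \leq G \leq 1$. We apply the product rule for differences to $g$, evaluating the factor $(1+F)^{-2}$ at the point where $F$ is larger. This gives
$$
|\nabla g| \leq 2 |\nabla G| + \frac{|\nabla G'|}{(1+s)(1+s')} \leq C \varkappa |\nabla F| + C \sqrt\varkappa \, |\nabla G'|.
$$
Consequently, for every $r \in \RR$, including $r=0$,
$$
|\nabla F_{\rho_0+r} \, \nabla g| \leq C \big( \varkappa (\nabla F_{\rho_0+r})^2 + \varkappa (\nabla F)^2 + (\nabla G')^2 \big).
$$
By \eqref{eq:G} at time $t'$ and \eqref{eq:lines},
$$
\sum_{j=1}^n \int_{\RR^n} (\nabla_{j,u} G')^2 \, dx \leq C S_{\rho_0}(t', e^{t-t'} u) \leq C \la u \ra^8 E(t').
$$
Inserting these bounds and \eqref{eq:compare} into \eqref{eq:weak}, we conclude that
\begin{equation}\label{eq:pair}
\Big| \int_{\RR^n} G(x,t') \, \partial_t G(x,t) \, dx \Big| \leq C_q \Big( E(t) + E(t') + \int_\RR \omega(r) E_{\rho_0+r}(t) \, dr \Big).
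\end{equation}
Finally,
$$
\int_{\RR^n} \big( G(x,t+h) - G(x,t) \big)^2 dx = \int_0^h \int_{\RR^n} \big( G(x,t+h) - G(x,t) \big) \partial_t G(x,t+v) \, dx \, dv.
$$
We apply \eqref{eq:pair} to the two resulting terms, integrate in $t$, and use Lemma~\ref{lem:energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
By Fact~\ref{fact:NT} and homogeneity, it suffices to prove that
\begin{equation}\label{eq:goal}
\big| \{ \MM_{[r,nr]} f > C_1 \} \big| \leq C_q \log^2 n \, \|f\|_1, \qquad r>0,
\end{equation}
for some absolute constant $C_1$ and all $f$ as above.

We use a dyadic chaining of Rademacher--Menshov type. Let $J = \lceil \log_2 n \rceil$. For $\theta \in [0,1)$ define
$$
X_\theta(x) = \sum_{i=1}^J \ \sum_{t \in \theta + 2^{-i}\ZZ} \big( G(x,t+2^{-i}) - G(x,t) \big)^2.
$$
By Lemma~\ref{lem:time} with $h = 2^{-i}$, the average of $\|X_\theta\|_1$ over $\theta$ is at most $C_q J \|f\|_1$. We fix $\theta$ for which $\|X_\theta\|_1 \leq C_q J \|f\|_1$. Given $t \in \theta + 2^{-J}\ZZ$, let $t_*$ be the largest element of $\theta + \ZZ$ not exceeding $t$. Expanding $t - t_*$ in base $2$ and using the Cauchy--Schwarz inequality, we get
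\begin{equation}\label{eq:chain}
\big( G(x,t) - G(x,t_*) \big)^2 \leq J X_\theta(x).
\end{equation}

For each radius $r' \in [r,nr]$ there exists $t \in \theta + 2^{-J}\ZZ$ with $r' \leq e^t N^{1/q} \leq e^{1/n} r'$. By \eqref{eq:K}, the average of $f$ over $x + r'B$ is then at most $C_1 F(x,t)$, where $C_1$ is absolute. The corresponding numbers $t_*$ belong to a set $\mathcal T$ with at most $\log n + 3$ elements.

Suppose that $\MM_{[r,nr]} f(x) > C_1$. Then $F(x,t)>1$, that is, $G(x,t) > \frac12$, for one of these $t$. By \eqref{eq:chain}, either $J X_\theta(x) > \frac1{16}$, or $G(x,t_*) > \frac14$. In the latter case $F(x,t_*) > \frac13$. Therefore,
$$
\big| \{ \MM_{[r,nr]} f > C_1 \} \big| \leq 16 J \|X_\theta\|_1 + 3 \sum_{t \in \mathcal T} \|F(\cdot,t)\|_1 \leq C_q (J^2 + \log n) \|f\|_1,
$$
which proves \eqref{eq:goal}.
\end{proof}

Let us close with a comment on the range of $q$. The second estimate in \eqref{eq:D} holds for every $q \in [1,2)$. Closeness to $1$ or $2$ was used only to control the nonlinear remainder $S_\phi - D_\phi$. We do not know whether (C) is true for the intermediate exponents, and so for them the conclusion of Theorem~\ref{thm:main} remains open. The method does not apply for $q>2$, because then $p$ has real zeros and the symbol $a$ has poles.

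\end{document}
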